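\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}
\newcommand{\bt}{\mathbf t}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bE}{\mathbf E}
\newcommand{\sL}{\mathscr L}
\newcommand{\sS}{\mathscr S}
\newcommand{\sY}{\mathscr Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Second harmonic generation with local data]{Inverse problems for Maxwell's equations with anisotropic second harmonic generation and local data}
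\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an inverse boundary value problem for the time-harmonic Maxwell equations with second harmonic generation, when the fields are prescribed and measured only on an arbitrary nonempty open part of the boundary. We prove that these measurements determine the scalar permittivity and permeability, assumed to be $C^3$, and every component of the second order susceptibility tensors. The same holds for any polynomial nonlinear polarization. The determination of the permittivity and permeability from such data appears to be new for the linear equations as well.
\end{abstract}

\maketitle

\section{Introduction}

An intense beam of frequency $\omega$ passing through a crystal with no center of symmetry produces light of frequency $2\omega$. This effect, \emph{second harmonic generation} (SHG), serves both as a source of short wavelengths and as a contrast mechanism in microscopy. It is governed by a tensor of order three, which records the symmetry and the orientation of the material. In imaging one would like to find this whole tensor, although only a small part of the surface of the specimen may be within reach.

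In this paper we prove uniqueness in that situation. Throughout, $\Omega\subset\R^3$ is a bounded connected open set with smooth boundary. The electric and magnetic fields at the two frequencies satisfy
\begin{equation}\label{eq:NL}
\left\{\begin{aligned}
&\nabla\times E^{k\omega}-ik\omega\mu^{k\omega}H^{k\omega}=0,\\
&\nabla\times H^{k\omega}+ik\omega\varepsilon^{k\omega}E^{k\omega}+ik\omega P^{k\omega}(x,E^\omega,E^{2\omega})=0,
\end{aligned}\right.\qquad k=1,2.
\end{equation}
The permittivities $\varepsilon^{k\omega}$ and permeabilities $\mu^{k\omega}$ are scalar functions. For SHG the nonlinear polarization is
\begin{equation}\label{eq:SHG}
P^\omega_l=\sum_{i,j}\chi^\omega_{lij}(x)\overline{E^\omega_i}E^{2\omega}_j,\qquad
P^{2\omega}_l=\sum_{i,j}\chi^{2\omega}_{lij}(x)E^\omega_iE^\omega_j,\qquad \chi^{2\omega}_{lij}=\chi^{2\omega}_{lji}.
\end{equation}
Assylbekov and Zhou \cite{AZ2} studied the case $\chi^\omega_{lij}=\chi^{2\omega}_{lij}=\chi^{(2)}_l\delta_{ij}$. Their theorem states that measurements on all of $\p\Omega$ determine $\varepsilon,\mu\in C^3$ and the three functions $\chi^{(2)}_l\in C^1$. We keep their regularity assumption on $\varepsilon,\mu$, replace $\p\Omega$ by an arbitrary open patch, and determine all $27+18$ coefficients in \eqref{eq:SHG}.

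Problems of this kind go back to Calder\'on \cite{Cal}. Uniqueness in his conductivity problem with full data was proved in \cite{SU} by means of complex geometrical optics (CGO) solutions. For the linear Maxwell equations with full data, uniqueness is due to \cite{OPS,OS}; see \cite{CZ,Pi} for less regular coefficients. With local data it is known when the inaccessible boundary lies in a plane or a sphere \cite{COS}, and when the coefficients are known near the boundary \cite{BMR}. A partial data result under other geometric conditions is in \cite{COST}. Nonlinear Maxwell equations were treated by higher order linearization in \cite{AZ1,Car,AZ2} with full data, and by Lu \cite{Lu} with partial data on a homogeneous linear background.

For scalar equations, the problem with data on an arbitrary patch was settled only recently. Its linearization at the zero potential was solved in \cite{DKSU}. The smooth local Calder\'on problem was solved in \cite{OAI}, and \cite{CFKU} extended that method to magnetic Schr\"odinger operators and to the density of products of their solutions. Feizmohammadi and Krupchyk \cite{FK} then found a proof for $-\Delta+q$ based on CGO solutions and a Phragm\'en--Lindel\"of principle in the complex frequencies. Their method is the starting point of ours.

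\subsection{Direct problem}
Fix $3<p\le6$. Let $\nu$ be the outer unit normal, $\bt(E)=\nu\times E|_{\p\Omega}$, and let $\Div$ be the surface divergence. We write $TW=TW^{1-1/p,p}_{\Div}(\p\Omega)$ for the Banach space of tangential fields $f$ such that $f$ and $\Div f$ are of class $W^{1-1/p,p}$, and we set
\[
W^{1,p}_{\Div}(\Omega)=\{E\in W^{1,p}(\Omega;\C^3):\bt(E)\in TW\}.
\]
A triple $(\varepsilon,\mu,\omega)$ is called \emph{regular} if $\varepsilon,\mu\in C^3(\overline\Omega;\C)$ have positive real parts on $\overline\Omega$ and $\omega>0$ is not resonant. The last condition means that
\begin{equation}\label{eq:lin}
\nabla\times E-i\omega\mu H=0,\qquad \nabla\times H+i\omega\varepsilon E=0
\end{equation}
has no nonzero $L^2$ solution with $\bt(E)=0$. It excludes a discrete set of frequencies. We assume:
\begin{itemize}
\item[(H)] The triples $(\varepsilon^{k\omega},\mu^{k\omega},k\omega)$, $k=1,2$, are regular. The components of $P=(P^\omega,P^{2\omega})$ are polynomials in $E^\omega,E^{2\omega},\overline{E^\omega},\overline{E^{2\omega}}$ with coefficients in $W^{1,p}(\Omega;\C)$ and with no terms of degree less than two.
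\end{itemize}
This includes \eqref{eq:SHG}, with or without additional tensorial Kerr terms. The direct problem is handled as in \cite{AZ2}.

\begin{theorem}\label{thm:direct}
Assume {\rm(H)}. There are $\epsilon,\epsilon',C>0$ with the following property. If $f=(f^\omega,f^{2\omega})\in TW^2$ and $\|f\|<\epsilon$, then \eqref{eq:NL} has exactly one solution of norm at most $\epsilon'$ in $W^{1,p}_{\Div}(\Omega)^4$ with $\bt(E^{k\omega})=f^{k\omega}$, $k=1,2$. Its norm is at most $C\|f\|$.
\end{theorem}

\subsection{Inverse problem}
For a nonempty open set $\Gamma\subset\p\Omega$, the \emph{local admittance map} is
\[
\Lambda^\Gamma(f)=\big(\bt(H^\omega)|_\Gamma,\ \bt(H^{2\omega})|_\Gamma\big),\qquad f\in TW^2,\quad \|f\|<\epsilon,\quad\supp f\subset\Gamma .
\]
The main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\p\Omega$ be any nonempty open set. Let $\varepsilon_j^{k\omega},\mu_j^{k\omega},P_j$, $j=1,2$, satisfy {\rm(H)}. If $\Lambda^\Gamma_1(f)=\Lambda^\Gamma_2(f)$ for all sufficiently small $f\in TW^2$ supported in $\Gamma$, then
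\[
\varepsilon_1^{k\omega}=\varepsilon_2^{k\omega},\qquad \mu_1^{k\omega}=\mu_2^{k\omega}\quad(k=1,2),\qquad P_1=P_2\qquad\text{in }\Omega .
\]
In particular, both tensors in \eqref{eq:SHG} are determined.
\end{theorem}

Nothing is assumed about the shape of $\p\Omega\setminus\Gamma$, and the coefficients are not assumed to agree on or near the boundary. Theorem \ref{thm:main} rests on two results about the linear equations. For a regular triple, let $\sS(\Gamma)$ be the space of solutions $U=(E,H)\in W^{1,p}_{\Div}(\Omega)^2$ of \eqref{eq:lin} with $\supp\bt(E)\subset\Gamma$.

\begin{theorem}\label{thm:lin}
Let $(\varepsilon_j,\mu_j,\omega)$, $j=1,2$, be regular, and let $\Gamma\subset\p\Omega$ be nonempty and open. Suppose that $\bt(H_1)=\bt(H_2)$ on $\Gamma$ whenever $U_j\in\sS_j(\Gamma)$ and $\bt(E_1)=\bt(E_2)$. Then $\varepsilon_1=\varepsilon_2$ and $\mu_1=\mu_2$.
\end{theorem}

\begin{theorem}\label{thm:dense}
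Let $m\ge3$, let $(\varepsilon_j,\mu_j,\omega_j)$, $1\le j\le m$, be regular, and let $\Gamma_j\subset\p\Omega$ be nonempty open sets with $\Gamma_1=\Gamma_2$. Let $\chi(x)$ be an $m$-linear form on $\C^3$ with coefficients in $L^\infty(\Omega)$. If
\[
\int_\Omega\chi(E_1,\dots,E_m)\,dx=0\qquad\text{for all }U_j\in\sS_j(\Gamma_j),
\]
then $\chi=0$.
\end{theorem}

\begin{remark}{\rm
If the linear parameters are known, our proof determines $P$ from inputs on $\Gamma$ and observations on any nonempty open set $\Gamma'$, even one disjoint from $\Gamma$. We do not treat matrix-valued $\varepsilon$ and $\mu$. For those, uniqueness can hold at best up to a change of variables, and the CGO solutions used here are not available.}
\end{remark}

The scheme of \cite{FK} is to insert two CGO solutions in an integral identity. The result is exponentially small when both solutions decay away from the patch, and the $\bar\p$-equation in the frequency carries this smallness to large, almost opposite frequencies. Three difficulties arise for Maxwell's equations. First, the $\bar\p$-equation mixes the polarizations of an auxiliary Schr\"odinger system, whose solutions are in general not electromagnetic fields. We use a second order operator that turns \emph{every} solution of this system into such a field. Second, this operator causes polynomial growth in the frequency, and $C^3$ coefficients give a weaker $\bar\p$-estimate than smooth ones. We prove a version of the principle of \cite{FK} that tolerates both losses. Third, one of the two leading amplitudes contains a term that we cannot compute locally. For this reason the tensor $\chi$ is recovered in three steps, ordered so that this term never contributes.

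Section \ref{sec:direct} proves Theorem \ref{thm:direct}. Section \ref{sec:asym} reduces Theorem \ref{thm:main} to Theorems \ref{thm:lin} and \ref{thm:dense}. Sections \ref{sec:cgo} and \ref{sec:PL} contain the CGO solutions and the Phragm\'en--Lindel\"of principle, and Section \ref{sec:proof} completes the proof.

\section{Well-posedness of the direct problem}\label{sec:direct}

Dot products are complex bilinear. When dealing with \eqref{eq:lin} we replace $(\varepsilon,\mu,\omega)$ by $(\omega\varepsilon,\omega\mu,1)$ and write
\[
\sL U=(\nabla\times H+i\varepsilon E,\ \nabla\times E-i\mu H),\qquad U=(E,H).
\]
Green's formula reads
\begin{equation}\label{eq:green}
\int_\Omega(\sL U\cdot U'-U\cdot\sL U')\,dx=\int_{\p\Omega}\big(\bt(H)\cdot E'-\bt(H')\cdot E\big)\,dS .
\end{equation}
We recall the linear theory.

\begin{lemma}\label{lem:lin}
Let $(\varepsilon,\mu,1)$ be regular.

{\rm(a)} For $J\in L^2(\Omega;\C^6)$ there is a unique $U=\cG J\in L^2(\Omega;\C^6)$ with $\sL U=J$ and $\bt(E)=0$. The operator $\cG$ is bounded on $L^2$, and $\int_\Omega\cG J\cdot J'=\int_\Omega J\cdot\cG J'$.

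{\rm(b)} For $J\in W^{1,p}(\Omega;\C^6)$ and $f\in TW$, the problem $\sL U=J$, $\bt(E)=f$ has a unique $L^2$ solution. It lies in $W^{1,p}_{\Div}(\Omega)^2$, with norm at most $C(\|J\|_{W^{1,p}}+\|f\|_{TW})$.
\end{lemma}

Part (a) is the Fredholm alternative for the cavity problem (see \cite[Chapter 4]{Mo}) together with \eqref{eq:green}. Part (b) follows from (a) and the $L^p$ div--curl estimates; see \cite[Section 3.1]{AZ1} and \cite[Section 2]{AZ2}.

A solution of $\sL U=0$ in an open set satisfies
\[
\Delta E+\nabla(E\cdot\nabla\log\varepsilon)+i\nabla\mu\times H+\varepsilon\mu E=0
\]
and a similar equation for $H$. Thus $L^2_{\rm loc}$ solutions are $C^2$, and locally $|\Delta U|\le C(|U|+|\nabla U|)$. We shall use the unique continuation theorem for this inequality: a vector-valued $H^2_{\rm loc}$ solution in a connected open set vanishes if it vanishes in a nonempty open subset (see \cite{Ar}).

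\subsection*{Proof of Theorem \ref{thm:direct}}
Write $\bE=(E^\omega,E^{2\omega})$, and let $\bE_0$ consist of the electric fields of the linear solutions with data $f$. By Lemma \ref{lem:lin}, the problem is equivalent to
\begin{equation}\label{eq:fix}
\bE=\bE_0+\mathcal K P(\bE),
\end{equation}
where $\mathcal K$ is a bounded linear operator on $W^{1,p}(\Omega;\C^6)$ that depends only on the linear parameters. Since $W^{1,p}(\Omega)$ is an algebra, on its unit ball we have
\begin{equation}\label{eq:lip}
\|P(\bE)-P(\bE')\|\le C(\|\bE\|+\|\bE'\|)\|\bE-\bE'\|,\qquad P(0)=0 .
\end{equation}
For small $f$ the right side of \eqref{eq:fix} is therefore a contraction of a small ball, and its fixed point satisfies $\|\bE\|\le2\|\bE_0\|\le C\|f\|$. Lemma \ref{lem:lin}(b) supplies the magnetic fields and the estimate. \qed

\section{Asymptotics of the admittance map}\label{sec:asym}

Fix $f\in TW^2$ supported in $\Gamma$, and consider the data $sf$ for small $s>0$. By \eqref{eq:lip} and Lemma \ref{lem:lin}, the solution is $s$ times the linear solution with data $f$, up to $O(s^2)$ in $W^{1,p}_{\Div}(\Omega)^4$. Hence $\lim_{s\to0}s^{-1}\Lambda^\Gamma(sf)$ gives the two linear local admittance maps. Theorem \ref{thm:lin} then yields the assertions of Theorem \ref{thm:main} about $\varepsilon^{k\omega}$ and $\mu^{k\omega}$. The higher order terms give the following identity.

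\begin{proposition}\label{prop:asym}
Consider two systems satisfying {\rm(H)} with the same linear parameters. Suppose that their traces $\bt(H^{k\omega})$ agree on a nonempty open set $\Gamma'$ for all small data supported in $\Gamma$. Suppose that $P_1-P_2$ has no terms of degree less than $m$, and let $\Pi$ be its part of degree $m$. Then
\begin{equation}\label{eq:id}
\int_\Omega\Pi^{k\omega}(x,E^\omega,E^{2\omega})\cdot\wt E\,dx=0,\qquad k=1,2,
\end{equation}
for all $U^\omega\in\sS^\omega(\Gamma)$, $U^{2\omega}\in\sS^{2\omega}(\Gamma)$ and $\wt U\in\sS^{k\omega}(\Gamma')$.
\end{proposition}

\begin{proof}
Let $f$ be the data of $\bE_0=(E^\omega,E^{2\omega})$, and let $\bE_j=s\bE_0+O(s^2)$ solve the $j$th system with data $sf$. By \eqref{eq:fix} and \eqref{eq:lip},
$\|\bE_1-\bE_2\|\le Cs\|\bE_1-\bE_2\|+Cs^m$. So $\bE_1-\bE_2=O(s^m)$, and
\[
P_1(\bE_1)-P_2(\bE_2)=s^m\Pi(\bE_0)+O(s^{m+1}).
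\]
The difference of the two solutions at frequency $k\omega$ has $\bt(E)=0$ on $\p\Omega$ and $\bt(H)=0$ on $\Gamma'$. Pairing it with $\wt U$ in \eqref{eq:green} gives $\int_\Omega(P_1^{k\omega}(\bE_1)-P_2^{k\omega}(\bE_2))\cdot\wt E\,dx=0$. Divide by $s^m$ and let $s\to0$.
\end{proof}

Suppose now that $P_1\ne P_2$, and choose $m\ge2$ as above with $\Pi\neq0$. Represent $\Pi^{k\omega}$ by a symmetric $m$-linear map in the variable $(E^\omega,E^{2\omega},\overline{E^\omega},\overline{E^{2\omega}})\in(\C^3)^4$. Insert $\sum_{l=1}^mz_l\bE_l$ in \eqref{eq:id}, where $z_l\in\C$ and each linear solution $\bE_l$ has only one nonzero frequency component. Take the coefficient of $w_1\cdots w_m$, where $w_l$ is $z_l$ or $\bar z_l$. This isolates any chosen block of the multilinear map, evaluated on $m$ independent solutions or their conjugates. If $(E,H)$ solves \eqref{eq:lin}, then $(\overline E,-\overline H)$ solves it for the regular triple $(\bar\varepsilon,\bar\mu,\omega)$. Theorem \ref{thm:dense} with $m+1$ factors therefore shows that every block vanishes, a contradiction.

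It remains to prove Theorems \ref{thm:lin} and \ref{thm:dense}.

\section{Construction of complex geometrical optics solutions}\label{sec:cgo}

In this section $B$ is a ball, and $\varepsilon,\mu$ are $C^3$ functions with positive real parts near $\overline B$. Using principal branches, put
\[
a=\tfrac12\nabla\log\varepsilon,\qquad b=\tfrac12\nabla\log\mu,\qquad\kappa=\varepsilon^{1/2}\mu^{1/2}.
\]

\subsection{Reduction to a Schr\"odinger system}
We use a variant of the factorization of \cite{OS}, written with quaternions as in \cite{Kr}. Let $\mathbb H=\C\oplus\C^3$ be the algebra of complex quaternions, in which the product of two vectors is $\bp\bq=-\bp\cdot\bq+\bp\times\bq$. Let $\mathcal D=\sum_je_j\p_j$ act from the left, so that $\mathcal D^2=-\Delta$. For a row $Y=(\varphi+\bp,\psi+\bq)$ with values in $\mathbb H^2$, consider
\[
\mathcal DY-YW=0,\qquad W=\begin{pmatrix}a&i\kappa\\-i\kappa&b\end{pmatrix}.
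\]
The scalar and vector parts of this system are
\begin{equation}\label{eq:dirac}
\begin{aligned}
\nabla\cdot\bp-a\cdot\bp&=i\kappa\psi,&\qquad \nabla\varphi-a\varphi+\nabla\times\bp+a\times\bp&=-i\kappa\bq,\\
\nabla\cdot\bq-b\cdot\bq&=-i\kappa\varphi,& \nabla\psi-b\psi+\nabla\times\bq+b\times\bq&=i\kappa\bp .
\end{aligned}
\end{equation}
The two vector equations say precisely that
\begin{equation}\label{eq:EH}
E=\mu^{1/2}\bq-i\nabla(\varepsilon^{-1/2}\varphi),\qquad H=\varepsilon^{1/2}\bp+i\nabla(\mu^{-1/2}\psi)
\end{equation}
satisfy $\sL(E,H)=0$. It is important that $\varphi$ and $\psi$ need not vanish. From $\nabla\cdot(\varepsilon E)=0$ and \eqref{eq:dirac} we also get
\begin{equation}\label{eq:phi}
\Delta\varphi=V\varphi-2i\nabla\kappa\cdot\bq,\qquad V=\nabla\cdot a+a\cdot a-\kappa^2 .
\end{equation}

Cut off $W$ outside $\overline B$, so that $W\in C^2_c(B')$ for a larger ball $B'$. If $Y=\mathcal DX+XW$, then
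\[
\mathcal DY-YW=-\Delta X+QX,\qquad QX=\sum_je_jX\p_jW-XW^2 .
\]
Here $Q$ is an $8\times8$ matrix of class $C^1_c(B')$. Thus every solution of $(-\Delta+Q)X=0$ gives a solution of Maxwell's equations in $B$, through a second order differential operator with bounded coefficients.

\subsection{The solutions and their dependence on the frequency}
A vector $\zeta\in\C^3\setminus\{0\}$ is \emph{null} if $\zeta\cdot\zeta=0$. Then $\Re\zeta\perp\Im\zeta$, and both have length $|\zeta|/\sqrt2$. The null vectors with a given real part form a circle, which we parametrize by the angle as $\zeta_\phi$, $0\le\phi<2\pi$. Let $\cN$ be the set of null vectors with $|\zeta|>L$.

\begin{proposition}\label{prop:cgo}
Let $L\ge1$ be large enough. For $\zeta\in\cN$ and $X_0\in\mathbb H^2$ there is a solution $U(\zeta,X_0)\in L^2(B)$ of $\sL U=0$, linear in $X_0$ and continuous in $\zeta$, which is given by \eqref{eq:EH} with a solution of \eqref{eq:dirac} of the form
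\begin{equation}\label{eq:Y}
Y=e^{\zeta\cdot x}(\zeta X_0+Y'),\qquad\|Y'\|_{H^1(B)}+|\zeta|^{-1}\|Y'\|_{H^2(B)}\le C|X_0| .
\end{equation}
In particular,
\begin{equation}\label{eq:Ubound}
\|e^{-\zeta\cdot x}U(\zeta,X_0)\|_{L^2(B)}\le C|\zeta|^2|X_0| .
\end{equation}
If $z\mapsto\zeta(z)\in\cN$ is holomorphic, then $z\mapsto U(\zeta(z),X_0)\in L^2(B)$ is $C^1$, and
\begin{equation}\label{eq:dbar}
\p_{\bar z}U(\zeta,X_0)=\int_0^{2\pi}U(\zeta_\phi,X_\phi)\,d\phi,\qquad\int_0^{2\pi}|X_\phi|\,d\phi\le C\frac{|\zeta'|}{|\zeta|^{3/2}}|X_0|,
\end{equation}
for some $X_\phi\in\mathbb H^2$, where $\Re\zeta_\phi=\Re\zeta(z)$.
\end{proposition}

\begin{proof}
For $\rho\in\R^3\setminus\{0\}$, Faddeev's right inverse of $-\Delta$ is
\[
G_\rho g(x)=-(2\pi)^{-3}\int_{\R^3}\frac{1}{w\cdot w}\Big(\int e^{w\cdot(x-y)}g(y)\,dy\Big)d\xi,\qquad w=\rho+i\xi .
\]
If $\zeta$ is null, $\Re\zeta=\rho$, $|\zeta|\ge1$ and $g\in L^2(B')$, then by \cite{SU} and interior elliptic estimates
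\begin{equation}\label{eq:SU}
\|e^{-\zeta\cdot x}G_\rho(e^{\zeta\cdot x}g)\|_{H^k(B')}\le C|\zeta|^{k-1}\|g\|_{L^2},\qquad k=0,1,2 .
\end{equation}
For large $|\zeta|$ the operator $I+G_\rho Q$ is therefore invertible on $L^2(B')$. Set
\[
X=(I+G_\rho Q)^{-1}(e^{\zeta\cdot x}X_0)=e^{\zeta\cdot x}(X_0+r),\qquad g=Q(X_0+r).
\]
By \eqref{eq:SU}, $\|g\|_{H^1}\le C|X_0|$. The operator in \eqref{eq:SU} is a convolution and sends $g$ to $-r$. Applying it to $\nabla g$ gives $\|r\|_{H^{k+1}(B')}\le C|\zeta|^{k-1}|X_0|$ for $k=0,1,2$. Since $Y'=\zeta r+\mathcal Dr+(X_0+r)W$, we obtain \eqref{eq:Y} and \eqref{eq:Ubound}.

The $\bar\p$-equation is classical (see \cite{BC} and \cite[Proposition 2.2]{FK}). We derive it in order to estimate it for $Q\in C^1$. In the sense of distributions,
\[
(\nabla_\rho+i\nabla_\xi)\frac1{w\cdot w}=4\pi\bar w\,\delta(w\cdot w),
\]
where $\delta$ is the Dirac mass in $\C$. The measure $\delta(w\cdot w)\,d\xi$ is $(4|\rho|)^{-1}d\phi$ on the circle $w=\zeta_\phi$. For a test function, the inner integral in the definition of $G_\rho$ is holomorphic in $w$ and decays rapidly in $\xi$. Integrating in $\xi$, we find that $\nabla_\rho G_\rho$ has the smooth kernel
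\[
-\frac1{8\pi^2|\rho|}\int_0^{2\pi}\overline{\zeta_\phi}\,e^{\zeta_\phi\cdot(x-y)}\,d\phi .
\]
So $\rho\mapsto G_\rho$ is $C^1$ with values in the bounded operators from $L^2(B')$ to $H^2(B')$. This gives the asserted regularity in $\zeta$ and $z$. Moreover,
\[
\p_{\bar z}X=-\tfrac12(I+G_\rho Q)^{-1}(\overline{\zeta'}\cdot\nabla_\rho G_\rho)QX,
\]
which yields the formula in \eqref{eq:dbar} with
\[
X_\phi=\frac{\overline{\zeta'\cdot\zeta_\phi}}{16\pi^2|\rho|}\,\widehat g(\xi_\phi),\qquad i\xi_\phi=\zeta_\phi-\zeta .
\]
Since $\zeta'\cdot\zeta=0$, we have $|X_\phi|\le C|\zeta'||\rho|^{-1}|\widehat{\nabla g}(\xi_\phi)|$. The point $\xi_\phi$ runs over a circle of radius $|\rho|$, which has bounded length in each unit cube. Sobolev's inequality on the cubes of a unit lattice gives
\[
\int_0^{2\pi}|\widehat{\nabla g}(\xi_\phi)|^2|\rho|\,d\phi\le C\|\widehat{\nabla g}\|^2_{H^2(\R^3)}\le C\|\nabla g\|_{L^2}^2\le C|X_0|^2,
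\]
because $g$ is supported in $B'$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We shall use two polarizations. For a null vector $\zeta$ put $n(\zeta)=\bar\zeta\times\zeta/|\zeta|^2$. This vector depends smoothly on the complex line through $\zeta$, and
\begin{equation}\label{eq:n}
n\cdot\zeta=0,\qquad n\cdot n=-1,\qquad n\times\zeta=\zeta,\qquad\zeta^\perp=\operatorname{span}\{\zeta,n\}.
\end{equation}
Let $U^{\rm I}$ and $U^{\rm II}$ correspond to $X_0=(-\bar\zeta/|\zeta|^2,0)$ and $X_0=(0,-\bar\zeta/|\zeta|^2)$. Then $|X_0|=|\zeta|^{-1}$, and $\zeta X_0$ equals $(1+n,0)$ and $(0,1+n)$, respectively. By \eqref{eq:EH} and \eqref{eq:Y},
\begin{equation}\label{eq:amp}
\begin{aligned}
e^{-\zeta\cdot x}E^{\rm I}&=-i\varepsilon^{-1/2}\zeta+O(1),\\
e^{-\zeta\cdot x}H^{\rm I}&=\varepsilon^{1/2}n(\zeta)+\beta^{\rm I}\zeta/|\zeta|+O(|\zeta|^{-1}),\\
e^{-\zeta\cdot x}E^{\rm II}&=\mu^{1/2}n(\zeta)+\beta^{\rm II}\zeta/|\zeta|+O(|\zeta|^{-1})
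\end{aligned}
\end{equation}
in $L^2(B)$. The scalar functions $\beta^{\rm I},\beta^{\rm II}$ depend on $\zeta$. They are bounded in $L^2(B)$, but need not be small.

\section{A Phragm\'en--Lindel\"of principle}\label{sec:PL}

Following \cite{FK}, call $(\zeta,\eta)\in\cN^2$ \emph{admissible} if $\Re(\zeta+\eta)=Ae_1$ with $A\ge1$. For such a pair we write
\[
D=\Re(\zeta-\eta),\qquad y=D/A,\qquad t=|y| .
\]
Thus $\Re\zeta=A(e_1+y)/2$ and $\Re\eta=A(e_1-y)/2$. Let $\cT$ be a continuous function on the admissible pairs with values in a finite-dimensional complex normed space. Let $\mathfrak m(A,D)$ be the maximum of $|\cT|$ over the pairs with given $A$ and $D$. This function is continuous.

\begin{proposition}\label{prop:PL}
Suppose that, for some $C_0,c_0,d>0$,
\begin{enumerate}
\item[(i)] $\mathfrak m\le C_0(A+|D|)^4$;
\item[(ii)] $\mathfrak m\le C_0e^{-c_0A}$ when $t\le d$;
\item[(iii)] along every holomorphic disc of admissible pairs, $\cT$ is $C^1$ and
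\[
|\p_{\bar z}\cT|\le C_0\big(|\zeta'||\zeta|^{-3/2}+|\eta'||\eta|^{-3/2}\big)\,\mathfrak m .
\]
\end{enumerate}
Then $\mathfrak m\le C|D|^4e^{-cA}$ for $t\ge t_0$, where $C,c,t_0>0$ depend only on $C_0,c_0,d,L$.
\end{proposition}

For bounded scalar $\cT$, and with the exponent $2$ in place of $3/2$, the corresponding statement is \cite[Proposition 2.3]{FK}. We follow the strategy of that paper, which is to rule out large maxima of a weighted function by means of holomorphic discs.

\subsection{Holomorphic discs}

\begin{lemma}\label{lem:disc}
Assume {\rm(iii)}. Let $N\ge1$ and $\tau,\lambda,M>0$. Consider a holomorphic disc of admissible pairs on $|z|<1/N$, along which $|\zeta|,|\eta|\ge\tau/N$ and $|\zeta'|,|\eta'|\le N\tau$. Let $\Phi$ and $F$ be real functions on the disc such that
\[
\Phi+\lambda F\text{ is harmonic},\qquad\Delta F(0)\ge1/N,\qquad\|F\|_{C^3}\le N .
\]
If $\mathfrak m\le Me^\Phi$ on the disc and $|\cT|=Me^\Phi$ at $z=0$, then $\min(1,\lambda)\le C\tau^{-1/2}$, where $C$ depends only on $N$ and $C_0$.
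\end{lemma}

\begin{proof}
By Taylor's formula there are $r=r(N)>0$ and a holomorphic function $h$ such that $\Re h(0)=\Phi(0)$ and $\Phi\le\Re h-\lambda|z|^2/(8N)$ for $|z|\le r$. The Cauchy--Pompeiu formula for $M^{-1}e^{-h}\cT$ on $|z|\le r$ gives $1\le e^{-\lambda r^2/(8N)}+C\tau^{-1/2}$.
\end{proof}

Our discs are explicit. The map
\[
\sigma(s)=\big(2s_1s_2,\ s_1^2-s_2^2,\ i(s_1^2+s_2^2)\big)
\]
is an immersion of $\C^2\setminus\{0\}$ onto the set of null vectors, and $|\Re\sigma(s)|=|s|^2$. Any pair of null vectors can be written as $\zeta=\sigma(u+v)$, $\eta=-\sigma(u-v)$ with $|v|\le|u|$. Then
\begin{equation}\label{eq:spin}
\begin{aligned}
Z:=\zeta+\eta&=4\big(u_1v_2+u_2v_1,\ u_1v_1-u_2v_2,\ i(u_1v_1+u_2v_2)\big),\\
w:=\zeta-\eta&=2\sigma(u)+2\sigma(v).
\end{aligned}
\end{equation}
The substitution
\begin{equation}\label{eq:flow}
(u_j,v_j)\mapsto(e^{z_j}u_j,e^{-z_j}v_j),\qquad j=1,2,
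\end{equation}
leaves $Z_2$ and $Z_3$ unchanged, so it preserves the condition $\Re Z\in\R e_1$. Complex lines in the variables $(z_1,z_2)$ give holomorphic discs. Along them, $A$ and $D$ are harmonic.

\begin{lemma}\label{lem:trans}
Let $\zeta,\eta$ be null, with $\Re Z=Ae_1$ and $A>0$. Let $\ell\in\R^3\setminus\{0\}$. If the differential of $\ell\cdot y$ under \eqref{eq:flow} vanishes at $z_1=z_2=0$, then $y_1=0$ and $\ell$ is parallel to $e_1$.
\end{lemma}

\begin{proof}
The derivatives $(Z_1',w')\in\C^4$ with respect to $z_1$ and $z_2$ satisfy
\[
\zeta\cdot(Z_1'e_1+w')=0,\qquad\eta\cdot(Z_1'e_1-w')=0 .
\]
These two equations are independent because $Z_1\ne0$. For the same reason $(u_j,v_j)\ne0$ for $j=1,2$, so the two derivatives are independent and span the space of solutions. The hypothesis says that $\ell\cdot w'-(\ell\cdot y)Z_1'$ vanishes on this space. Hence, for some $\alpha,\beta\in\C$,
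\[
\ell\cdot w'-(\ell\cdot y)Z_1'=\alpha\zeta\cdot(Z_1'e_1+w')+\beta\eta\cdot(Z_1'e_1-w')\qquad\text{on }\C^4 .
\]
In particular $\ell=\alpha\zeta-\beta\eta$. As $\ell$ is real and nonzero, $\Im(\alpha\zeta)=\Im(\beta\eta)$ and $|\alpha||\zeta|=|\beta||\eta|\ne0$. Evaluation at $(Z_1',w')=(A,D)$ gives $\alpha|\zeta|^2+\beta|\eta|^2=0$. Therefore $|\zeta|=|\eta|$, which means $y_1=0$, and $\beta=-\alpha$. Finally $Z=\ell/\alpha$, so $Ae_1=\Re(1/\alpha)\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:PL}}
All choices below depend on $\cT$ only through $C_0,c_0,d,L$.

\smallskip
\emph{Step 1: bounded $t$.} Let $\sY$ be the set of points of $\R^3\setminus\{\pm e_1\}$ that have a neighborhood in which $\mathfrak m(A,Ay)\le Ce^{-cA}$ for some $C,c>0$, uniformly over all $\cT$ satisfying (i)--(iii). This set is open and contains $0$. We claim:

\smallskip
\noindent\emph{Let $\sY$ contain an open ball with center $y_*$, and let $y^0\ne\pm e_1$ lie on its boundary. If $y^0_1\ne0$, or if $y^0-y_*$ is not parallel to $e_1$, then $y^0\in\sY$.}
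\smallskip

After passing to a smaller ball tangent at $y^0$, we may assume that all other points of the closed ball lie in $\sY$. Put $g(y)=|y^0-y_*|^2-|y-y_*|^2$. The null pairs with $\Re Z=e_1$ and $y$ near $y^0$ range over a compact set, and \eqref{eq:flow} commutes with dilations. By Lemma \ref{lem:trans}, there is a small $r>0$ with the following property. For every pair with $|y-y^0|\le2r$, on one of the discs $(z_1,z_2)=(z,0)$ or $(0,z)$, the gradient of $g(y(z))$ at $0$ is bounded below by a fixed positive constant. We take $2r<|y^0\pm e_1|$.

Let $h=e^{Kg}-1+\delta$. Since $A$ and $Ay$ are harmonic on the disc,
\[
\Delta_z\big(Ah(y)\big)=A\sum_{j=1}^2h''(\p_jy,\p_jy)
=AKe^{Kg}\big(K|\nabla_zg(y)|^2-2|\nabla_zy|^2\big),
\]
where $\p_1,\p_2$ are the real derivatives in $z$. Fix $K$ so large that this is at least $c_1A$ at $z=0$, with $c_1>0$. Next fix $\delta>0$ so small that the compact set $\{h\ge0\}\cap\{r\le|y-y^0|\le2r\}$ lies in $\sY$. Using (i) where $h<0$, we find $c>0$ such that
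\begin{equation}\label{eq:shell}
\mathfrak m\le CA^4e^{-cAh(y)}\qquad\text{for }r\le|y-y^0|\le2r .
\end{equation}
For small $\epsilon>0$ consider
\[
\Phi=-cAh(y)+(4+\epsilon A)\log A\qquad\text{on }\{A\ge A_0,\ |y-y^0|\le2r\},
\]
where $A_0\ge1$ is so large that all corresponding pairs are admissible. By (i), $\mathfrak me^{-\Phi}\to0$ as $A\to\infty$. So this function attains its maximum $M$, which we may assume to be positive.

Suppose that the maximum is attained with $|y-y^0|<r$ and $A\geq 2A_0$. Choose there a pair with $|\cT|=\mathfrak m$, and take the disc selected above, with a fixed radius small enough for it to stay in the region. On this disc $\Phi+cA(0)F$ is harmonic, where
\[
F(z)=\frac{A(z)}{A(0)}h(y(z))-\frac{4+\epsilon A(z)}{cA(0)}\log\frac{A(z)}{A(0)} .
\]
The first term is bounded in $C^3$, and the second is $O(\epsilon+1/A(0))$ in $C^3$. For small $\epsilon$ and large $A(0)$, Lemma \ref{lem:disc} gives $\min(1,cA(0))\le CA(0)^{-1/2}$. Thus $A(0)$ is bounded independently of $\epsilon$. By (i) and \eqref{eq:shell}, $M$ is bounded independently of $\epsilon$ in every case. Letting $\epsilon\to0$ extends \eqref{eq:shell} to $|y-y^0|\le2r$. Since $h(y^0)=\delta>0$, the claim follows.

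Each of the sets $\{\pm y_1>0\}\setminus\{\pm e_1\}$ is connected and meets $\sY$. If one of them were not contained in $\sY$, a ball in $\sY$ would touch the complement of $\sY$ at a point of that set, contrary to the claim. The same argument, with balls of radius less than $1$ centered on the plane $y_1=0$, then covers this plane. Hence $\sY=\R^3\setminus\{\pm e_1\}$.

\smallskip
\emph{Step 2: discs for large $t$.} Consider an admissible pair with $t$ large. We write $A,D,t$ for the values at this pair. Since $|\Re\zeta|+|\Re\eta|=2(|u|^2+|v|^2)$, we have $|D|/4\le|u|^2\le|D|$. In this step the $O$-terms are measured in $C^3(|z|\le1/8)$, with absolute constants.

If $|v|^2\le|u|^2/t$, take $z_1=z_2=z$. By \eqref{eq:spin},
\begin{equation}\label{eq:case1}
A(z)=A,\qquad|D(z)|=|D|e^{2\Re z}\big(1+O(t^{-1})\big).
\end{equation}

If $|v|^2>|u|^2/t$, then $|u||v|\ge At^{1/2}/4$. Put $j=u_1v_2-u_2v_1$. From \eqref{eq:spin} we get $Z\cdot Z=16j^2$ and $|Z|^2+16|j|^2=32|u|^2|v|^2$. Since $|Z\cdot Z|\ge|Z|^2-2A^2$, it follows that
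\[
|j|^2\ge|u|^2|v|^2-A^2/16\ge\tfrac12|u|^2|v|^2 .
\]
Take $z_1=-z_2=sz$ with $s=A/(8j)$, so that $|s|\le Ct^{-1/2}$ and $|s||u||v|\le CA$. The function $Z_1(z)=4(e^{2sz}u_1v_2+e^{-2sz}u_2v_1)$ has derivative $A$ at $0$. Therefore
\begin{equation}\label{eq:case2}
A(z)=A\big(1+\Re z+O(t^{-1/2})\big),\qquad|D(z)|=|D|\big(1+O(t^{-1/2})\big).
\end{equation}

For $0<\epsilon\le c$ define the weight
\[
\Phi=-cA-cA^{5/4}|D|^{-1/4}+(4+\epsilon A)\log|D| .
\]
If $A\ge4/c$, then by \eqref{eq:case1} and \eqref{eq:case2} the last term is harmonic on either disc up to $cA\,O(t^{-1/2})$. Hence $\Phi+\lambda F$ is harmonic, where $\lambda=cAt^{-1/4}$ and, respectively,
\[
F=e^{-\Re z/2}+O(t^{-1/4})\qquad\text{or}\qquad F=(1+\Re z)^{5/4}+O(t^{-1/4}).
\]
Fix $t_0\ge2L+2$, independently of $c$ and $\epsilon$, so that for $t\ge2t_0$ we have $\Delta F(0)\ge1/8$, and also $A(z)\ge A/2$ and $t(z)\ge t/2$ on the disc. Then $|\zeta|$ and $|\eta|$ are comparable to $|D|$ on the disc, and $|\zeta'|,|\eta'|\le C|D|$.

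\smallskip
\emph{Step 3: conclusion.} By Step 1 we can fix $c>0$ such that $\mathfrak m\le Ce^{-2cA}$ for $t_0\le t\le2t_0$. On $\{A\ge1,\ t\ge t_0\}$, (i) gives
\[
\mathfrak me^{-\Phi}\le Ce^{A(2c-\epsilon\log|D|)} .
\]
So $\mathfrak me^{-\Phi}$ attains its maximum $M$ on this set. If $M>0$ is attained with $t\ge2t_0$ and $A\ge\max(2,4/c)$, then Step 2 and Lemma \ref{lem:disc} give
\[
\min(1,cAt^{-1/4})\le C(At)^{-1/2},
\]
which bounds $A$. Thus the maximum is attained where $t\le2t_0$ or where $A$ is bounded independently of $\epsilon$. In both cases $M$ is bounded independently of $\epsilon$. Let $\epsilon\to0$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Localization of an integral identity}\label{sec:loc}
Let $\wt\Omega$ be the union of $\Omega$ and a small ball centered on $\Gamma$. We choose the ball so that $\wt\Omega\cap\p\Omega\subset\Gamma$, and so that all the coefficients $\varepsilon_j,\mu_j$ have $C^3$ extensions to $\wt\Omega$ with positive real parts. These extensions need not agree with one another.

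\begin{lemma}\label{lem:dual}
Let $(\varepsilon,\mu,1)$ be regular.

{\rm(a)} Let $\cV\subset\wt\Omega$ be a connected open set not contained in $\overline\Omega$. Suppose that $F\in L^2(\Omega;\C^6)$ vanishes in $\cV\cap\Omega$ and that $\int_\Omega F\cdot U=0$ for all $U\in\sS(\Gamma)$. Then $\int_\Omega F\cdot\cG J=0$ for every $J\in L^2(\Omega;\C^6)$ that vanishes outside $\cV$.

{\rm(b)} If $B_1\Subset\Omega$ is a ball, then every solution of $\sL U=0$ near $\overline{B_1}$ is a limit in $L^2(B_1)$ of elements of $\sS(\Gamma)$.
\end{lemma}

\begin{proof}
(a) For $\phi\in C_c^\infty(\wt\Omega;\C^6)$ we have $\phi-\cG\sL\phi\in\sS(\Gamma)$. So $\int_\Omega F\cdot\phi=\int_\Omega\cG F\cdot\sL\phi$. The extension of $\cG F$ by zero thus solves $\sL U=0$ in $\cV$, and it vanishes there by unique continuation. Hence $\int F\cdot\cG J=\int\cG F\cdot J=0$.

(b) Let $F\in L^2(B_1)$ annihilate $\sS(\Gamma)$. Let $\vartheta$ be a cutoff equal to $1$ near $\overline{B_1}$ and supported in the part of $\Omega$ where $\sL U=0$. Then $\vartheta U=\cG\sL(\vartheta U)$, and (a) with $\cV=\wt\Omega\setminus\overline{B_1}$ gives $\int F\cdot U=0$. Apply the Hahn--Banach theorem.
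\end{proof}

In both theorems we must show that a certain bounded function on $\Omega$, extended by zero, vanishes. Suppose that it does not. Let $\cV$ be a component of the complement of its support in $\wt\Omega$, chosen to contain a point outside $\overline\Omega$. Since $\wt\Omega$ is connected and $\cV\ne\wt\Omega$, there is an open ball in $\cV$ whose boundary contains a point $x_0\in\wt\Omega$ of the support. \emph{It suffices to prove that the function vanishes near $x_0$.} The point $x_0$ may lie in $\Omega$ or on $\Gamma$.

The information at our disposal will have the form
\begin{equation}\label{eq:bil}
\int_\Omega U_1\cdot MU_2\,dx=0\qquad\text{for all }U_j\in\sS_j(\Gamma),
\end{equation}
where $M\in L^\infty(\Omega;\C^{6\times6})$, extended by zero, vanishes in $\cV$. By Lemma \ref{lem:dual}(a), applied to each factor in turn, \eqref{eq:bil} remains true if we add to $U_j$ any field $\cG_jJ_j$ with $J_j=0$ outside $\cV$.

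Now let $\vartheta_0\in C_c^\infty(\wt\Omega)$, and let $U_j$ solve $\sL_jU_j=0$ merely near $\supp\vartheta_0$. Put
\[
J_j=\sL_j(\vartheta_0U_j)=(\nabla\vartheta_0\times H_j,\nabla\vartheta_0\times E_j).
\]
Then $\vartheta_0U_j-\cG_jJ_j\in\sS_j(\Gamma)$, so we may insert the fields $\vartheta_0U_j-\cG_j(1_{\Omega\setminus\cV}J_j)$ in \eqref{eq:bil}. Since $\cG_j$ is bounded on $L^2$, this gives
\begin{equation}\label{eq:locest}
\Big|\int\vartheta_0^2\,U_1\cdot MU_2\,dx\Big|\le C\|M\|_{\infty}\big(\|U_1\|_{L^2(S')}\|U_2\|_{L^2(S)}+\|U_1\|_{L^2(S)}\|U_2\|_{L^2(S')}\big),
\end{equation}
where $S=\supp\vartheta_0\setminus\cV$ and $S'=\supp\nabla\vartheta_0\setminus\cV$.

As in \cite{DKSU}, we invert in the sphere that touches $x_0$. Composing the inversion with an orientation-reversing similarity, we obtain an orientation-preserving M\"obius map $\Psi$ and a ball $B=B(0,r)$ such that $\Psi(0)=x_0$, $\Psi(\overline B)\subset\wt\Omega$ and
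\[
\Psi(B\setminus K)\subset\cV,\qquad K=\{|x+e_1|\le1\}=\{x_1\le-|x|^2/2\}.
\]
Write $(\Psi')^T\Psi'=\lambda^2I$ with $\lambda>0$. If $(E,H)$ solves Maxwell's equations, then $(\Psi')^TE\circ\Psi$ and $(\Psi')^TH\circ\Psi$ solve them with the scalar coefficients $\lambda\,\varepsilon\circ\Psi$ and $\l\lambda\,\mu\circ\Psi$. The densities $\varepsilon E\cdot E'\,dx$ and $\mu H\cdot H'\,dx$ keep their form, and bounded tensors are transformed invertibly into bounded tensors. From now on we work in $B$ and keep the same letters for the transformed objects, including $\Omega$. Thus $M=0$ in $B\setminus K$, and \eqref{eq:locest} holds with $S,S'\subset K$.

Next we choose the frequencies. Fix a real vector $\xi\perp e_1$, and take a positive orthonormal basis $e_1,e_2',e_3'$ with $\xi=|\xi|e_2'$. For large $A$ set
\[
Z=Ae_1+i\xi,\qquad R=(A^2-|\xi|^2)^{1/2},\qquad\theta_\pm=R^{-1}(Ae_2'-i|\xi|e_1)\pm ie_3' .
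\]
The vectors $\theta_\pm$ are null, span $Z^\perp$ and converge to $e_2'\pm ie_3'$ as $A\to\infty$. They satisfy $\theta_+\cdot\theta_-=2$ and $Z\times\theta_\pm=\mp iR\theta_\pm$. For either sign define
\begin{equation}\label{eq:phases}
\zeta=\frac Z2+\tau\theta_\pm-\frac{R^2}{16\tau}\theta_\mp,\qquad\eta=Z-\zeta,\qquad\tau=e^{\delta A}.
\end{equation}
These vectors are null, with $\zeta=\tau\theta_\pm+O(A)$ and $\eta=-\tau\theta_\pm+O(A)$. In what follows, $O$-terms refer to $A\to\infty$, and their constants may depend on $\xi$, $\delta$ and $M$. Note that $|e^{Z\cdot x}|\le1$ on $K$.

\begin{proposition}\label{prop:key}
Let $\vartheta\in C_c^\infty(B)$ equal $1$ near $0$. There is $\delta_0>0$, independent of $\xi$ and of the matrix $M$ in \eqref{eq:bil}, such that for $0<\delta\le\delta_0$ and $|X_0|,|X_0'|\le1$ the frequencies \eqref{eq:phases} satisfy
\[
\int_B\vartheta\,U_1(\zeta,X_0)\cdot MU_2(\eta,X_0')\,dx=O(\tau^{-1}).
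\]
\end{proposition}

\begin{proof}
We may assume $\|M\|_\infty\le1$. Take $\vartheta_0\in C_c^\infty(B)$ equal to $1$ on $B(0,r/2)$. For any admissible pair, let $\cT(\zeta,\eta)$ be the bilinear form
\[
(X_0,X_0')\mapsto\int_B\vartheta_0^2\,U_1(\zeta,X_0)\cdot MU_2(\eta,X_0')\,dx,
\]
measured in the operator norm. Conditions (i) and (iii) of Proposition \ref{prop:PL} follow from \eqref{eq:Ubound} and \eqref{eq:dbar}. If $t\le d=r/32$, then $x\cdot\Re\zeta$ and $x\cdot\Re\eta$ are at most $A(x_1+dr)/2$ in $B$. We have $x_1\le0$ on $S$ and $x_1\le-r^2/8$ on $S'$. So \eqref{eq:locest} gives $|\cT|\le CA^4e^{-Ar^2/32}$, which implies (ii).

For the pairs \eqref{eq:phases}, $|D|\sim2\tau$ and $t\to\infty$. Hence $\cT=O(\tau^4e^{-cA})$, with $c$ independent of $M$ and $\xi$. Since $x_1$ has a negative maximum on $K\cap\supp(\vartheta-\vartheta_0^2)$, we can replace $\vartheta_0^2$ by $\vartheta$ after decreasing $c$. Take $\delta_0=c/5$.
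\end{proof}

For a compactly supported distribution $u$, write $\wt u(Z)=\langle u,e^{Z\cdot x}\rangle$. The next lemma is classical; compare \cite[Section 2.3]{FK}.

\begin{lemma}\label{lem:laplace}
Let $c>0$. If $\wt u(Z)=O(e^{-cA})$ for each fixed $\xi\perp e_1$, then $u=0$ in $\{x_1>-c\}$. If $u$ is a vector field and $\theta_\pm\cdot\wt u(Z)=O(e^{-cA})$ for each $\xi$ and both signs, then $\nabla\times u=0$ in $\{x_1>-c\}$.
\end{lemma}

\begin{proof}
The function $e^{cz}\wt u(ze_1+i\xi)$ is entire of exponential type. It is polynomially bounded on the imaginary axis and bounded on the positive real axis. By the Phragm\'en--Lindel\"of theorem in two quadrants, it is polynomially bounded for $\Re z\ge0$. The Paley--Wiener--Schwartz theorem shows that the partial Fourier transform of $u$ in $(x_2,x_3)$, at each frequency, is supported in $x_1\le-c$. This proves the first assertion. For the second, note that $Z\times v$ is a combination of $\theta_\pm$ with coefficients $O(A)$, for every $v\in\C^3$. So the first assertion applies to $v\cdot\nabla\times u$, with any constant smaller than $c$.
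\end{proof}

\subsection{Part I: the linear parameters}
We prove Theorem \ref{thm:lin}. Given $U_j\in\sS_j(\Gamma)$, let $U_1'\in\sS_2(\Gamma)$ have the same electric trace as $U_1$. Then $U_1-U_1'$ has $\bt(E)=0$ on $\p\Omega$ and $\bt(H)=0$ on $\Gamma$. Also $\sL_2(U_1-U_1')=(\sL_2-\sL_1)U_1$. By \eqref{eq:green},
\begin{equation}\label{eq:linid}
\int_\Omega\big[(\varepsilon_1-\varepsilon_2)E_1\cdot E_2-(\mu_1-\mu_2)H_1\cdot H_2\big]dx=0 .
\end{equation}
This is of the form \eqref{eq:bil}, and we apply Section \ref{sec:loc} to the function $1_\Omega(\varepsilon_1-\varepsilon_2,\mu_1-\mu_2)$. In $B$ put $\alpha=\frac12(\log\varepsilon_1-\log\varepsilon_2)$, so that $|\Im\alpha|<\pi/2$, and
\[
f=1_\Omega\frac{\varepsilon_1-\varepsilon_2}{\varepsilon_1^{1/2}\varepsilon_2^{1/2}}=2\cdot1_\Omega\sinh\alpha,\qquad
g=1_\Omega\frac{\mu_1-\mu_2}{\mu_1^{1/2}\mu_2^{1/2}},
\]
\[
G=\tfrac12f(a_1-a_2)=1_\Omega\nabla\cosh\alpha .
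\]
These functions vanish outside $K$. We must show that $f=g=0$ near $0$.

Take $U_1=U_1^{\rm I}(\zeta)$ and $U_2=U_2^{\rm I}(\eta)$, with the frequencies \eqref{eq:phases}. By \eqref{eq:Y},
\[
\varphi_1=e^{\zeta\cdot x}(1+r_1),\qquad\varphi_2=e^{\eta\cdot x}(1+r_2),\qquad\tau\|r_j\|_{H^1(B)}+\|r_j\|_{H^2(B)}\le C,
\]
and $e^{-\zeta\cdot x}\bq_1$, $e^{-\eta\cdot x}\bq_2$ are $O(\tau^{-1})$ in $H^1(B)$. Write $F\simeq F'$ if $e^{-Z\cdot x}(F-F')=O(A^2/\tau)$ in $L^1(B)$. Then
\[
\varphi_1\varphi_2\simeq e^{Z\cdot x},\qquad\nabla(\varphi_1\varphi_2)\simeq Ze^{Z\cdot x},\qquad\Delta(\varphi_1\varphi_2)\simeq(Z\cdot Z+\Delta r_1+\Delta r_2)e^{Z\cdot x}.
\]
By \eqref{eq:phi} and \eqref{eq:dirac},
\[
\varphi_1\Delta\varphi_2\simeq V_2e^{Z\cdot x},\qquad
\bq_2\cdot\nabla\varphi_1=\nabla\cdot(\varphi_1\bq_2)-\varphi_1\nabla\cdot\bq_2\simeq i\kappa_2e^{Z\cdot x},
\]
and likewise with the indices exchanged. The current $J=\varphi_2\nabla\varphi_1-\varphi_1\nabla\varphi_2$ satisfies
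\begin{equation}\label{eq:J}
\tau^{-1}J\simeq2\theta_\pm e^{Z\cdot x},\qquad\nabla\cdot J\simeq(V_1-V_2)e^{Z\cdot x}.
\end{equation}
We have $\varepsilon_j^{1/2}E_j=\kappa_j\bq_j-i(\nabla\varphi_j-a_j\varphi_j)$, and
\begin{align*}
2(\nabla\varphi_1-a_1\varphi_1)\cdot(\nabla\varphi_2-a_2\varphi_2)={}&\Delta(\varphi_1\varphi_2)-\varphi_1\Delta\varphi_2-\varphi_2\Delta\varphi_1+(a_1-a_2)\cdot J\\
&-(a_1+a_2)\cdot\nabla(\varphi_1\varphi_2)+2a_1\cdot a_2\,\varphi_1\varphi_2 .
\end{align*}
With the bounded function $V_0=V_1+V_2-2a_1\cdot a_2+2\kappa_1^2+2\kappa_2^2$, these relations give
\[
-2\varepsilon_1^{1/2}\varepsilon_2^{1/2}E_1\cdot E_2\simeq(a_1-a_2)\cdot J+\big(Z\cdot Z-(a_1+a_2)\cdot Z-V_0+\Delta r_1+\Delta r_2\big)e^{Z\cdot x}.
\]
From \eqref{eq:n} and \eqref{eq:amp} we get
\[
\mu_1^{1/2}\mu_2^{1/2}H_1\cdot H_2\simeq-\kappa_1\kappa_2e^{Z\cdot x}.
\]

The terms $\Delta r_j$ are harmless. Indeed, the trace inequality gives
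\[
\|\nabla r_j\|^2_{L^2(\p\Omega\cap\supp\vartheta)}\le C\|r_j\|_{H^1(B)}\|r_j\|_{H^2(B)}\le C/\tau,
\]
so one integration by parts in $\Omega\cap B$ shows that $\int\vartheta fe^{Z\cdot x}\Delta r_j=O(A\tau^{-1/2})$. Proposition \ref{prop:key} now yields
\begin{multline}\label{eq:expand}
2\int\vartheta\,G\cdot J\,dx+\int\vartheta e^{Z\cdot x}\Big[f\big(Z\cdot Z-(a_1+a_2)\cdot Z-V_0\big)-2\kappa_1\kappa_2g\Big]dx\\
=O(A^2\tau^{-1/2}).
\end{multline}

We use \eqref{eq:expand} twice. First divide it by $\tau$. By \eqref{eq:J},
\[
\theta_\pm\cdot\int\vartheta Ge^{Z\cdot x}dx=O(A^2/\tau).
\]
Lemma \ref{lem:laplace} gives $\nabla\times G=0$ in a ball $B_*$ centered at $0$. Thus $G=\nabla\gamma$ in $B_*$, with $\gamma$ Lipschitz. Since $B_*\setminus K$ is connected, we may take $\gamma=0$ there.

Next choose $\vartheta$ supported in $B_*$. Then
\[
\int\vartheta\,G\cdot J\,dx=-\int\vartheta\gamma\,\nabla\cdot J\,dx-\int\gamma\,\nabla\vartheta\cdot J\,dx .
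\]
On $K\cap\supp\nabla\vartheta$ we have $x_1\le-c'<0$. The last integral is thus $O(\tau e^{-c'A})$, which is $O(\tau^{-1})$ if $\delta\le c'/2$. Insert this and \eqref{eq:J} in \eqref{eq:expand}, and apply Lemma \ref{lem:laplace}. We obtain, in the sense of distributions near $0$,
\begin{equation}\label{eq:f}
\Delta f+\nabla\cdot\big((a_1+a_2)f\big)=V_0f+2\kappa_1\kappa_2g+2(V_1-V_2)\gamma .
\end{equation}

Both $f$ and the right side of \eqref{eq:f} are bounded. Elliptic regularity gives first $f\in H^1$ and then $f\in H^2$ near $0$. In particular $f$ has no jump across $\p\Omega$, so $\alpha=0$ on $\p\Omega$ near $0$. Then $1_\Omega(\cosh\alpha-1)$ is Lipschitz near $0$, has gradient $G$ and vanishes outside $K$. Hence
\[
\gamma=1_\Omega(\cosh\alpha-1)=\tfrac12f\tanh(\alpha/2),
\]
and \eqref{eq:f} implies $|\Delta f|\le C(|f|+|\nabla f|+|g|)$ near $0$.

Exchanging $\varepsilon$ with $\mu$ and replacing $Y$ by $(\psi+\bq,-\varphi-\bp)$ preserves \eqref{eq:dirac}. This substitution sends $(E,H)$ to $(-H,E)$, changes the sign of \eqref{eq:linid}, and turns the expansion \eqref{eq:Y} of $U^{\rm II}$ into that of $U^{\rm I}$. The same calculation with the solutions $U_j^{\rm II}$ therefore gives $g\in H^2$ and $|\Delta g|\le C(|g|+|\nabla g|+|f|)$ near $0$. Since $f=g=0$ outside $K$, unique continuation shows that $f=g=0$ near $0$. This proves Theorem \ref{thm:lin}. \qed

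\subsection{Part II: the susceptibilities}
We prove Theorem \ref{thm:dense}, first for $m=3$. Apply Section \ref{sec:loc} to the function $\chi$, with $\Gamma=\Gamma_1=\Gamma_2$. Each $U_3\in\sS_3(\Gamma_3)$ is bounded, so \eqref{eq:bil} holds with $U_1\cdot MU_2=\chi(E_1,E_2,E_3)$. Because $\delta_0$ in Proposition \ref{prop:key} does not depend on $M$, the neighborhoods of $0$ obtained below do not depend on $U_3$.

The next lemma turns differential equations for such $M$ into algebraic conditions on $\chi$.

\begin{lemma}\label{lem:symbol}
Let $\mathcal O\subset B\cap\Omega$ be open and let $N\in L^\infty(\mathcal O;\C^{l\times3})$. Let $\ell(\p)$ be a row of constant coefficient differential operators, homogeneous of order $k\ge0$. Suppose that $\ell(\p)(NE_3)=0$ in $\mathcal O$ for all $U_3\in\sS_3(\Gamma_3)$. Then, for almost every $x\in\mathcal O$,
\[
\ell(\theta)N(x)w=0\qquad\text{for all null }\theta\text{ and all }w\in\theta^\perp .
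\]
\end{lemma}

\begin{proof}
Let $B_1\Subset\mathcal O$ be a ball. Its image under $\Psi$ is also a ball, so by Lemma \ref{lem:dual}(b) the equation holds in $B_1$ for every solution of $\sL_3U_3=0$ in $B$. Test it against $s^{-k}e^{-s\theta\cdot x}\phi$, where $\phi\in C_c^\infty(B_1)$, and let $s\to\infty$. By \eqref{eq:amp}, the choice $U_3=s^{-1}U_3^{\rm I}(s\theta)$ gives $\ell(\theta)N\theta=0$ almost everywhere. For $U_3=U_3^{\rm II}(s\theta)$ the term containing $\beta^{\rm II}$ therefore drops out, and we get $\ell(\theta)Nn(\theta)=0$ almost everywhere. Use a countable dense set of null vectors and \eqref{eq:n}.
\end{proof}

\emph{Step 1: the traceless symmetric part.} Let $\chi^s(u,v,w)=\frac12(\chi(u,v,w)+\chi(v,u,w))$, and put
\[
h=\vartheta\,\varepsilon_1^{-1/2}\varepsilon_2^{-1/2}\chi^s(\cdot,\cdot,E_3).
\]
Apply Proposition \ref{prop:key} to $U_1^{\rm I}(\zeta)$ and $U_2^{\rm I}(\eta)$, and divide by $\tau^2$. By \eqref{eq:amp},
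\[
\wt h(Z)(\theta_\pm,\theta_\pm)=O(A/\tau).
\]
For $v\in\C^3$ write $Z\times v=c_+\theta_++c_-\theta_-$, with $c_\pm=O(A)$. Since $h$ is symmetric,
\[
\wt h(Z)\big(Z\times v,Z\times(Z\times v)\big)=-iR\Big(c_+^2\,\wt h(Z)(\theta_+,\theta_+)-c_-^2\,\wt h(Z)(\theta_-,\theta_-)\Big)=O(A^4/\tau).
\]
The left side is $\ell_v(Z)\wt h(Z)$, where $\ell_v$ is a row of homogeneous cubic polynomials. By Lemma \ref{lem:laplace}, $\ell_v(\p)h=0$ in a neighborhood of $0$ that is independent of $v$.

For null $\theta$ we have $\theta\times(\theta\times v)=(\theta\cdot v)\theta$, and the vectors $\theta\times v$ with $\theta\cdot v\ne0$ span $\theta^\perp$. Lemma \ref{lem:symbol}, applied for a countable dense set of $v$, thus gives
\[
\chi^s(u,\theta,w)=0\qquad\text{for all null }\theta\text{ and all }u,w\in\theta^\perp,
\]
almost everywhere near $0$. Let $w,w',w''$ be a real orthonormal basis. Taking $\theta=w'\pm iw''$ and $u=\theta$ or $u=w$, we see that
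\[
\chi^s(u,v,w)=\lambda_1(w)\,u\cdot v+\lambda_2(w)(u\cdot w)(v\cdot w)\qquad\text{for all }u,v,
\]
with scalars $\lambda_1(w),\lambda_2(w)$. Write $w=(w_1+w_2)/\sqrt2$ with $w_1,w_2$ real and orthonormal. The last formula gives $\chi^s(w_1,w_2,w_j)=0$ for $j=1,2$. Hence $\lambda_2(w)=2\chi^s(w_1,w_2,w)=0$. Consequently, near $0$,
\begin{equation}\label{eq:reduced}
\chi(u,v,w)=(u\cdot v)(\mathbf c\cdot w)+(u\times v)\cdot\mathbf Cw,
\end{equation}
with a bounded vector field $\mathbf c$ and a bounded matrix field $\mathbf C$.

\smallskip
\emph{Step 2: the antisymmetric part.} Take $\vartheta$ supported where \eqref{eq:reduced} holds. Apply Proposition \ref{prop:key} to $U_1^{\rm II}(\zeta)$ and $U_2^{\rm I}(\eta)$, and divide by $\tau$. For null $\theta$, \eqref{eq:n} and \eqref{eq:reduced} give
\[
\chi(\theta,\theta,w)=0,\qquad\chi(n(\theta),\theta,w)=\theta\cdot\mathbf Cw .
\]
The function $\beta^{\rm II}$ in \eqref{eq:amp} thus contributes only to the error, and
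\[
\theta_\pm\cdot\int\vartheta e^{Z\cdot x}\mu_1^{1/2}\varepsilon_2^{-1/2}\mathbf CE_3\,dx=O(A/\tau).
\]
By Lemma \ref{lem:laplace}, $\nabla\times(\mu_1^{1/2}\varepsilon_2^{-1/2}\mathbf CE_3)=0$ near $0$. By Lemma \ref{lem:symbol}, $\theta\times\mathbf Cw=0$ for all null $\theta$ and all $w\in\theta^\perp$. For a real orthonormal basis $w,w',w''$, the vector $\mathbf Cw$ is then parallel to both $w'+iw''$ and $w'-iw''$. Hence $\mathbf C=0$ near $0$.

\smallskip
\emph{Step 3: the scalar part.} Shrink the support of $\vartheta$ again, and use $U_1^{\rm II}(\zeta)$ and $U_2^{\rm II}(\eta)$. By \eqref{eq:n}, \eqref{eq:amp} and Proposition \ref{prop:key},
\[
\int\vartheta e^{Z\cdot x}\mu_1^{1/2}\mu_2^{1/2}\,\mathbf c\cdot E_3\,dx=O(A/\tau).
\]
Lemma \ref{lem:laplace} gives $\mathbf c\cdot E_3=0$ near $0$, and Lemma \ref{lem:symbol} with $k=0$ gives $\mathbf c=0$ there. So $\chi=0$ near $0$, which proves Theorem \ref{thm:dense} for $m=3$.

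\smallskip
For $m>3$, fix $U_4,\dots,U_m$. The case $m=3$ shows that $\chi(\cdot,\cdot,\cdot,E_4,\dots,E_m)=0$. Applied to the tensor $(u\cdot v)(\mathbf c\cdot w)$, it also shows that a bounded vector field $\mathbf c$ vanishes if $\mathbf c\cdot E_j=0$ for all $U_j\in\sS_j(\Gamma_j)$. Removing the factors $E_4,\dots,E_m$ one at a time, we obtain $\chi=0$. This proves Theorem \ref{thm:dense}, and by Section \ref{sec:asym} it completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
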